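\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Decay of positional order in the 2D plasma]{Algebraic decay of positional order in the 2D plasma at any temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D one-component plasma of density $1/\pi$ at an arbitrary inverse temperature $\beta$. Elasticity theory predicts that its solid phase has only algebraic positional order, with exponent $\eta\simeq 2|G|^2/\beta$ at wave vector $G$. We prove the corresponding upper bound on Bragg peaks, with exactly this exponent at low temperature and with half of it at all temperatures. No assumption is made on the phase. We deduce that, for every $\beta$, (i) correlation functions factorize when one point is far from the others, uniformly in the particle number, and (ii) the pair correlation function of any thermodynamic limit converges to $1$ faster than $r^{-1/2}$.
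\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The 2D one-component plasma is the system of $N$ charges $x_1,\ldots,x_N\in\C$ with probability density
\begin{equation}\label{eq:Gibbs}
P_N(x_1,\ldots,x_N)=\frac1{Z_N}\prod_{i<j}|x_i-x_j|^\beta\, e^{-\frac\beta2\sum_j|x_j|^2}.
\end{equation}
The charges fill the disk $D(0,\sqrt N)$ with density $1/\pi$. The case $\beta=2$ is the Ginibre ensemble, and $\beta=2m$ describes the Laughlin state at filling $1/m$. Simulations indicate that the system freezes into a triangular solid at $\beta\approx140$, see the survey~\cite{Lew}.

Positional order in a region of size $R$ is measured by the Bragg amplitude
\begin{equation}\label{eq:Bragg}
\cA_R(G):=\sum_{j=1}^N\phi\Big(\frac{x_j-x_0}R\Big)e^{iG\cdot x_j},\qquad G\neq0,
\end{equation}
with $\phi$ a smooth window. Its mean square is of order $R^2$ in a fluid. It is of order $R^4$ in a true crystal having $G$ as a reciprocal lattice vector. A 2D solid should lie in between, because of transverse phonons~\cite{Jan,AlaJan,NelHal}. For an incompressible solid of shear modulus $\mu_{\rm sh}$, elasticity theory gives
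\begin{equation}\label{eq:prediction}
\E|\cA_R(G)|^2\approx R^{4-\eta},\qquad \eta=\frac{|G|^2}{4\pi\beta\mu_{\rm sh}}.
\end{equation}
The triangular Coulomb lattice of density $1/\pi$ has $\mu_{\rm sh}=1/(8\pi)$, see~\cite{AlaJan,Fis}. The predicted low temperature exponent is thus
\begin{equation}\label{eq:eta}
\eta(G):=\frac{2|G|^2}{\beta}.
\end{equation}
At the first Bragg peak $|G|^2=8\pi/\sqrt3$, so that $\eta=16\pi/(\sqrt3\beta)$.

Our purpose is to prove that the plasma is never more ordered than this. The closest rigorous results that we know of are the following.

\medskip
\noindent$\bullet$ For planar spin systems, McBryan and Spencer~\cite{McBSpe} bounded correlations by the power law of spin-wave theory, using a complex translation. For particles in the continuum, the arguments of~\cite{Mer,FroPfi,Ric} exclude the breaking of translation symmetry. They do not give a power law, and their assumptions rule out Coulomb forces. See~\cite{MarMer} for an early adaptation to the plasma.

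\smallskip
\noindent$\bullet$ Lebl\'e~\cite{Leb24} proved that the infinite-volume limit points of the plasma (confined by a hard wall) are translation invariant for every $\beta$. An approximate finite-volume version, with a logarithmic gain, underlies his hyperuniformity theorem~\cite{Leb21}.

\smallskip
\noindent$\bullet$ Correlations are explicit at $\beta=2$, and Boursier and Lebl\'e~\cite{BouLeb} have recently established a fluid phase at high temperature. For general $\beta$ one has local laws~\cite{ArmSer}, sharp estimates on smooth linear statistics~\cite{LebSer,BBNY,Ser} and upper bounds on correlation functions~\cite{Tho,AmeTro}.

\medskip
To our knowledge, at low temperature neither a bound $R^{4-c}$ in~\eqref{eq:prediction} nor an algebraic decay of the pair correlation function was known.

Theorem~\ref{thm:cluster} below is related to work of Rougerie~\cite{Rou}, who studies the free energy of the $\beta=2$ plasma with clusters of pinned charges. He regards the pinned charges as members of a larger plasma, so that the partition function becomes a correlation function. Translation invariance and clustering of the Ginibre kernel then show that a cluster can be moved at no cost in correlation energy, and that distant clusters decouple.

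We ask similar questions at any temperature. No kernel is available for general $\beta$, so we estimate directly the cost of moving a cluster, and we deduce properties of correlations. There are three steps.

\medskip
\noindent(i) We translate a cluster by $s$, dragging the surrounding charges along an area-preserving flow spread over mesoscopic scales. The change in energy is a polynomial in $s$, up to any negative power of $R$. It may therefore be continued to complex $s$ as in~\cite{McBSpe}, although the interaction is singular.

\smallskip
\noindent(ii) The quadratic term is an elastic energy. Its isotropic part is the same for all typical configurations, and equals that of the triangular lattice. The rest is a random coefficient, which mechanical stability bounds by the isotropic part.

\smallskip
\noindent(iii) This coefficient enters through a singular integral of the position of the cluster. It thus averages out in~\eqref{eq:Bragg}, which yields the exponent~\eqref{eq:eta}.

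\section{Model and results}

\subsection{Notation}

We fix $\beta>0$ and $0<\alpha<1$, and call $D(0,\alpha\sqrt N)$ the \emph{bulk}. Constants may depend on $\alpha$ and $\beta$, but never on $N$, $R$ or positions in the bulk. We set
\[
X:=\sum_j\delta_{x_j},\qquad \mu:=\frac1\pi\mathbf 1_{D(0,\sqrt N)},\qquad \nu:=X-\mu,
\]
and write $\nu(f)=\int f\,d\nu$. For a kernel $k$ we put
\[
\langle k\rangle:=\iint_{x\neq y}k(x,y)\,d\nu(x)\,d\nu(y).
\]
The symbol $O_*(B)$ stands for a random variable whose $L^q$ norm is at most $C_qB$ for every $q<\infty$. We fix a smooth radial function $0\le\vartheta\le1$, supported in $D(0,1)$ and equal to $1$ on $D(0,1/2)$.

The $k$-point correlation function is
\begin{equation}\label{eq:rho}
\rho_k(w_1,\ldots,w_k):=\frac{N!}{(N-k)!}\int P_N(w_1,\ldots,w_k,x_{k+1},\ldots,x_N)\,dx_{k+1}\cdots dx_N,
\end{equation}
with $\rho_0=1$. Up to explicit factors, it is the partition function of $N-k$ mobile charges in the field of $k$ pinned ones. A \emph{thermodynamic limit} is a weak limit of the law of $X$ along a sequence $N\to\infty$. Such limits exist by~\cite{ArmSer}.

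\subsection{Main results}

\begin{theorem}[\textbf{Bragg peaks}]\label{thm:Bragg}\mbox{}\\
There is an absolute constant $\eta_0>0$ with the following property. Let $\beta>0$, $G\neq0$, $\eta=2|G|^2/\beta$ and
\[
\eta_*:=\begin{cases}\eta&\mbox{if }\eta\le\eta_0,\\ \eta/2&\mbox{otherwise.}\end{cases}
\]
For every $\phi\in C^\infty_c(D(0,1))$ and $\varepsilon>0$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
\E|\cA_R(G)|^2\le CR^\varepsilon\left(R^{4-\eta_*}+R^2\right)
\end{equation}
for all $N$, $R\ge1$ and $x_0$ such that $D(x_0,2R)$ lies in the bulk.
\end{theorem}

The radius $R$ may be macroscopic. For $\beta$ large, \eqref{eq:main} gives the exponent $16\pi/(\sqrt3\beta)$ at the first Bragg peak. For $|G|^2\ge2\beta$ it gives the fluid scaling $R^{2+\varepsilon}$. This covers all reciprocal vectors of the triangular lattice when $\beta\le4\pi/\sqrt3\approx7.26$, in particular for the Laughlin state at filling $1/3$.

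Next we turn to pointwise estimates.

\begin{theorem}[\textbf{Clustering of correlation functions}]\label{thm:cluster}\mbox{}\\
Let $\beta>0$, $k\ge1$ and $R\ge3$. Assume that $D(w_1,R)$ lies in the bulk, and that $w_2,\ldots,w_k$ lie in the bulk outside of $D(w_1,R)$. Then
\begin{equation}\label{eq:cluster}
\Big|\rho_k(w_1,\ldots,w_k)-\frac1\pi\rho_{k-1}(w_2,\ldots,w_k)\Big|\le C_k\frac{\log\log R}{\log R}.
\end{equation}
In particular $\rho_1=1/\pi+O(\log\log N/\log N)$ uniformly in the bulk.
\end{theorem}

\begin{theorem}[\textbf{Algebraic decay of the pair correlation}]\label{thm:pair}\mbox{}\\
Let $\beta>0$. Every thermodynamic limit is invariant under translations and rotations, and has a continuous two-point function $\pi^{-2}g(|x-y|)$. For $r\ge3$,
\begin{equation}\label{eq:pair}
|g(r)-1|\le\frac{C}{\sqrt r}\,\frac{\log\log r}{\log r},
\end{equation}
with $C$ depending only on $\beta$.
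\end{theorem}

The translation invariance is Lebl\'e's result~\cite{Leb24}. We include a short proof because our confinement differs from his.

\begin{remark}[Optimality]\mbox{}\\
We prove upper bounds only. A matching lower bound in~\eqref{eq:prediction} would establish the existence of the solid phase, which remains open. If that phase behaves as predicted, the constant $2$ in~\eqref{eq:eta} cannot be increased. After averaging over orientations, such a solid has $g(r)-1$ oscillating with amplitude $r^{-1/2-\eta}$. The power $1/2$ in~\eqref{eq:pair} should then be the best one valid for all $\beta$. We have not computed $\eta_0$.\hfill$\diamond$
\end{remark}

The proofs are arranged as follows:
\begin{itemize}
\item Section~\ref{sec:elastic} computes the energy needed to move clusters of charges.
\item Section~\ref{sec:Bragg} continues this motion to complex times and proves Theorem~\ref{thm:Bragg}.
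\item Section~\ref{sec:corr} uses the pinned charge representation~\eqref{eq:rho} to prove Theorems~\ref{thm:cluster} and~\ref{thm:pair}.
\item Appendix~\ref{app} states the known fluctuation bounds on which we rely, and derives from them a bound on $\langle k\rangle$. It also defines the \emph{bricks}, and the \emph{size} of a kernel on a brick, that we use throughout Section~\ref{sec:elastic}.
\end{itemize}
All three theorems are clear for bounded $R$ or $r$ (using Lemma~\ref{lem:pinned} for the last two), so we take these parameters large.

\section{Elastic considerations}\label{sec:elastic}

In this section $r_0$ is a large length with $r_0\le N^{1/20}$, and
\[
d:=r_0^{1/20}.
\]
A disk of radius $O(r_0^2)$ centered in the bulk lies in the bulk associated with a slightly larger $\alpha$. We use this without further comment.

\subsection{Energy along a flow}

The logarithmic potential of $\mu$ is $|x|^2/2$ plus a constant on $D(0,\sqrt N)$. Hence
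\begin{equation}\label{eq:split}
\log P_N=\frac\beta2\big\langle\log|x-y|\big\rangle-X(\zeta)+\mathrm{const},
\end{equation}
where $\zeta$ vanishes on $D(0,\sqrt N)$. Let $v:\C\to\C$ be a smooth divergence-free vector field supported in the bulk, and let $\Phi^s$ be its flow, acting on all particles. The flow preserves $\mu$, so
\begin{equation}\label{eq:S}
S(s):=\log\frac{P_N(\Phi^sX)}{P_N(X)}=\frac\beta2\Big\langle\log\frac{|\Phi^sx-\Phi^sy|}{|x-y|}\Big\rangle,\qquad \E\,e^{S(s)}=1 .
\end{equation}
We call $Q:=-S''(0)$ the \emph{stiffness} of $v$. We write
\[
\partial v=i\omega,\qquad\dbar v=\sigma,
\]
where $\omega$ is real because $v$ is divergence-free.

\begin{definition}[\textbf{Admissible fields}]\mbox{}\\
The field $v$ is \emph{admissible} if, for some compact subset $E$ of the bulk, the function $\lambda:=r_0+\operatorname{dist}(\,\cdot\,,E)$ satisfies
\[
\int_\C\lambda^{-3}\le C,\qquad |D^mv|\le C_m\lambda^{-m}\quad\mbox{for all }m\ge0 .
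\]
We denote by $I$ the number of disks $D(x,\lambda(x)/4)$ needed to cover $\supp v$.
\end{definition}

Let $\kappa(x,y):=\overline{(x-y)}/(x-y)$ and, for $j=0,1,2$,
\[
T_j(\varphi):=\Big\langle\varphi(x)\,\kappa(x,y)^j\,\vartheta\Big(\frac{x-y}d\Big)\Big\rangle .
\]
Counting pairs of particles with~\eqref{eq:number} gives a crude bound. If $k$ vanishes for $|x-y|>d$ and $|k|\le\epsilon\lambda(x)^{-2}$, with $x$ confined to $O(I)$ disks $D(x',\lambda(x')/4)$, then
\begin{equation}\label{eq:crude}
\langle k\rangle=O_*(\epsilon d^2I).
\end{equation}

\begin{lemma}[\textbf{Derivatives of the energy}]\label{lem:deriv}\mbox{}\\
Let $v$ be admissible. For $k\ge2$ and $|s|\le r_0^{1/2}$,
\begin{equation}\label{eq:deriv}
S^{(k)}(s)=O_*(Ir_0^{2-k}).
\end{equation}
Moreover
\begin{equation}\label{eq:Q}
\frac2\beta Q=\frac1\pi\int|\sigma|^2+\Re T_2(\sigma^2)-\Re T_1\big(v\cdot\nabla\sigma-2i\omega\sigma\big)+O_*\big(Ir_0^{-1/10}\big).
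\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal L=v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$, $u_j=(v\cdot\nabla)^{j-1}v$ and
\[
[u]:=\frac{u(x)-u(y)}{x-y}=\int_0^1(\partial u+\kappa\,\dbar u)\big(y+t(x-y)\big)\,dt .
\]
Then $\mathcal L\log|x-y|=\Re[v]$ and $\mathcal L[u_j]=[u_{j+1}]-[u_j][v]$. Thus $\mathcal L^k\log|x-y|$ is the real part of a combination of products $[u_{j_1}]\cdots[u_{j_m}]$ with $j_1+\cdots+j_m=k$. Since $|D^mu_j|\le C\lambda^{1-j-m}$, its size on a brick is at most
\[
\frac{C\lambda_-^{1-k}}{\lambda_-+|x-y|},\qquad\lambda_-:=\min(\lambda(x),\lambda(y)).
\]
It vanishes unless $x$ or $y$ is in $\supp v$. Both properties survive composition with $\Phi^s$. Indeed $|D^m(\Phi^s-\mathrm{id})|\le C|s|\lambda^{-m}$, and $[u]$ becomes $[u\circ\Phi^s]/(1+[\Phi^s-\mathrm{id}])$.

We apply Lemma~\ref{lem:bricks}. Each of the $I$ disks accounts for $O(\lambda^2\ell^{-2})$ near bricks of dyadic radius $\ell$. These bricks contribute $O_*(Ir_0^{2-k}\ell^{-2})$ in total. The far bricks contribute $O_*(Ir_0^{1-k}\int\lambda^{-3})$. Summing gives~\eqref{eq:deriv}.

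For $k=2$ the kernel is $\Re([u_2]-[v]^2)$. By the same count, inserting $\vartheta((x-y)/d)$ costs $O_*(Id^{-2})$. We have
\[
\partial u_2=|\sigma|^2-\omega^2+iv\cdot\nabla\omega,\qquad\dbar u_2=v\cdot\nabla\sigma .
\]
Hence, for $|x-y|\le d$ and with coefficients evaluated at $x$,
\[
\Re([u_2]-[v]^2)=|\sigma|^2+\Re\big((v\cdot\nabla\sigma-2i\omega\sigma)\kappa\big)-\Re(\sigma^2\kappa^2)+O(d\lambda^{-3}).
\]
The remainder contributes $O_*(Id^3/r_0)$ by~\eqref{eq:crude}. Finally, restoring the diagonal,
\[
T_0(|\sigma|^2)=\iint|\sigma(x)|^2\,\vartheta\Big(\frac{x-y}d\Big)d\nu(x)d\nu(y)-X(|\sigma|^2).
\]
The double integral has a kernel that is smooth at scale $d$, so it is $O_*(Id^{-2})$ by~\eqref{eq:onebrick}. The last term is $\pi^{-1}\int|\sigma|^2+O_*(Ir_0^{-2})$ by~\eqref{eq:fluct}.
\end{proof}

\subsection{Absence of shear stress}

The term $T_1$ is the ``anisotropy'' of~\cite{LebSer,Ser} and the ``angle term'' of~\cite{BBNY}. In those works it is shown to be small by comparing free energies. We need all of its moments, and we give a direct proof: a rigid rotation of a large disk reverses the shear stress, but costs little more than a surface energy.

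\begin{lemma}[\textbf{The shear stress is small}]\label{lem:stress}\mbox{}\\
Let $v$ be admissible and let $\varphi$ be supported in $\supp v$, with $|\varphi|+\lambda|\nabla\varphi|\le C\lambda^{-2}$. Then $T_1(\varphi)=O_*(Ir_0^{-1/10})$.
\end{lemma}

\begin{proof}
Let $\varrho=r_0^{1/2}$. Fix a point of the bulk and take it as the origin of coordinates. Let $0\le\chi\le1$ be radial, equal to $1$ on $D(0,\varrho)$ and to $0$ outside of $D(0,\varrho+\sqrt\varrho)$, with $|D^m\chi|\le C_m\varrho^{-m/2}$. We call the set $\{\varrho\le|x|\le\varrho+\sqrt\varrho\}$ the \emph{ring}.

\medskip
\noindent\textbf{Step 1: a soft cut.} Mark each particle $x_j$ independently with probability $\chi(x_j)$. Let $X_1$ consist of the marked particles, and put $\nu_1=X_1-\chi\mu$ and $\nu_2=\nu-\nu_1$.

Let $f$ be a test function on a disk of radius $\ell$, normalized so that the maximum in~\eqref{eq:fluct} equals $1$. If the disk avoids the ring, then $\nu_i(f)=O_*(1)$. If it meets the ring and $\ell\le C\varrho$, then
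\begin{equation}\label{eq:marked}
\nu_i(f)=O_*\Big(\sqrt{\ell\min(\ell,\sqrt\varrho)}\Big).
\end{equation}
Indeed, given $X$, the difference $\nu_1(f)-\nu(\chi f)$ is a sum of $O_*(\ell\min(\ell,\sqrt\varrho))$ independent, centered and bounded variables. Also $\nu(\chi f)=O_*(1+\ell/\sqrt\varrho)$, as one sees by cutting $\chi f$ into pieces whose diameter is comparable to $\sqrt\varrho$ plus their distance to the ring.

We use bricks for $\lambda(x)=\varrho+|x|$. At most $C\varrho\max(\ell,\sqrt\varrho)\ell^{-2}$ near bricks of radius $\ell$ lie within distance $C\ell$ of the ring. Consider a kernel of size at most $\varrho/(\varrho+|x-y|)$, vanishing unless $x$ or $y$ is in $D(0,6\varrho)$, and integrate it against $\nu_i\otimes\nu_j$. By~\eqref{eq:marked}, these bricks and the far ones contribute
\begin{equation}\label{eq:ring}
O_*\big(\varrho^{3/2}\log\varrho\big).
\end{equation}
The other near bricks of radius $\ell$ contribute $O_*(\varrho^2\ell^{-2})$, and they do not contribute at all if $i\ne j$. The same holds when $\nu_1$ is rotated about the origin.

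\medskip
\noindent\textbf{Step 2: rotating and shearing.} Let $\xi\in\{1,i\}$. Let $\Psi^t$ be the flow of a divergence-free field $u$ supported in $D(0,4\varrho)$, with $u(x)=\xi\bar x$ on $D(0,3\varrho)$ and $|D^mu|\le C_m\varrho^{1-m}$. Take $t=\pm\varrho^{-1/4}$.

Rotate the marked particles by an angle $\theta$, then apply $\Psi^t$ to all particles. Call $\Sigma(t,\theta)$ the resulting change of $\log P_N$. The rotation preserves Lebesgue measure and the probability of each marking. Hence $\E e^{\Sigma(t,\theta)}=1$. By Jensen's inequality, the averages
\[
\Sigma_\pm(t):=\int_0^{2\pi}\Sigma(t,\theta)\,\frac{1\pm\cos2\theta}{2\pi}\,d\theta
\]
satisfy $\E e^{\Sigma_\pm(t)}\le1$. Their positive parts are thus $O_*(1)$.

By~\eqref{eq:split}, $\frac2\beta\Sigma=J_{11}+J_{22}+2J_{12}$, where $J_{ij}$ is the change in the integral of $\log|x-y|$ against $\nu_i\otimes\nu_j$. On the support of $\nu_1$ we have $\Psi^tx=x\cosh t+\xi\bar x\sinh t$. Taylor's formula in $t$ and Step~1 give
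\[
J_{11}=t\Re\big(\xi e^{-2i\theta}\cT\big)+O_*(t^2\varrho^2),\qquad J_{22}=tU+O_*(t^2\varrho^2).
\]
Here $\cT:=\iint_{x\ne y}\kappa\,d\nu_1d\nu_1$, and $U$ depends neither on $t$ nor on $\theta$.

The kernel of $J_{12}$ is
\[
\log\frac{|\Psi^t(e^{i\theta}x)-\Psi^ty|}{|e^{i\theta}x-y|}+\log|e^{i\theta}x-y|-\log|x-y| .
\]
The first term is covered by~\eqref{eq:ring}. So is the difference of the last two, smoothly restricted to $|y|\ge3\varrho$. In the remaining region we treat the last two terms separately, and we split off $k_0(z):=\vartheta(z)\log|z|\le0$ from each logarithm. The smooth parts have size $O(\log\varrho)$, so they contribute $O_*(\varrho^{3/2}\log^2\varrho)$.

The terms with $k_0$ only involve points within distance $1$ of the ring. Those in which $\mu$ appears are $O_*(\varrho^{3/2})$. Among the particle-particle terms, $-k_0(x-y)$ is nonnegative and can be dropped from a lower bound. For the other one we use
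\[
\int_0^{2\pi}|k_0(e^{i\theta}x-y)|\,d\theta\le\frac C\varrho\,\mathbf 1_{||x|-|y||\le1}.
\]
There are $O_*(\varrho^{5/2})$ such pairs, so this term is $O_*(\varrho^{3/2})$ after averaging in $\theta$. Altogether,
\[
\frac2\beta\Sigma_\pm(t)\ge t\Big(U\pm\frac12\Re(\xi\cT)\Big)+O_*\big(\varrho^{3/2}\log^2\varrho\big).
\]
The maximum of the main term over the four choices of signs is at least $|t||\Re(\xi\cT)|/2$. Using both values of $\xi$, we obtain $\cT=O_*(\varrho^{7/4}\log^2\varrho)$.

\medskip
\noindent\textbf{Step 3: conclusion.} By Step~1, inserting $\vartheta((x-y)/d)$ in $\cT$ costs $O_*(\varrho^2d^{-2}+\varrho^{3/2}\log\varrho)$. Averaging over the marks then replaces $d\nu_1(x)d\nu_1(y)$ by $\chi(x)\chi(y)d\nu(x)d\nu(y)$. Replacing $\chi(y)$ by $\chi(x)$ costs $O_*(\varrho d^3)$, by counting pairs. Thus, for every center $c$ in the bulk,
\[
T_1\big(\chi^2(\cdot-c)\big)=O_*\big(\varrho^2r_0^{-1/10}\big).
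\]
Since $\int|\varphi|\le CI$, integration in $c$ proves the lemma for $\varphi*\chi^2/\int\chi^2$. This function differs from $\varphi$ by $O(\varrho\lambda^{-3})$, and~\eqref{eq:crude} handles the difference.
\end{proof}

\subsection{The cost of moving clusters}

There remains the term $T_2$. It need not be small: it would not be in a phase with square symmetry. We bound it by a probabilistic version of Born's stability criterion~\cite{Bor}. For $c$ in the bulk, put
\[
\psi_c:=\vartheta\Big(\frac{\cdot-c}{r_0^{3/2}}\Big),\qquad a_0(c):=\frac{\pi\,T_2(\psi_c^2)}{\int\psi_c^2}.
\]

\begin{lemma}[\textbf{Stability}]\label{lem:stab}\mbox{}\\
We have $(|a_0(c)|-1)_+=O_*(r_0^{-1/20})$.
\end{lemma}

\begin{proof}
For an angle $\theta$ and $b\in\{0,\pi/2\}$, consider the transverse wave
\[
v_b=2ir_0\,\dbar\Big(\psi_c\cos\big(e^{i\theta}\cdot x/r_0+b\big)\Big).
\]
It is admissible, with $E=\overline{D(c,r_0^{3/2})}$ and $I\le Cr_0$. By~\eqref{eq:deriv}, its stiffness satisfies $-Q_b=S(1)+S(-1)+O_*(1)$. Since $\E e^{S(\pm1)}=1$, the negative part of $Q_b$ is $O_*(1)$. On the other hand,
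\[
\sum_b|\sigma_b|^2=\frac{\psi_c^2}{4r_0^2}+O(r_0^{-5/2}),\qquad\sum_b\sigma_b^2=-e^{4i\theta}\frac{\psi_c^2}{4r_0^2}+O(r_0^{-5/2}).
\]
Lemmas~\ref{lem:deriv} and~\ref{lem:stress} and~\eqref{eq:crude} then give
\[
Q_0+Q_{\pi/2}=\frac{\beta\int\psi_c^2}{8\pi r_0^2}\Big(1-\Re\big(e^{4i\theta}a_0(c)\big)\Big)+O_*(r_0^{9/10}).
\]
The prefactor is of order $r_0$. Hence $(\Re(e^{4i\theta}a_0(c))-1)_+=O_*(r_0^{-1/10})$ for every $\theta$. We conclude by summing over $\lceil r_0^{1/20}\rceil$ equally spaced values of $4\theta$.
\end{proof}

From now on $R\le\sqrt N$ is large, $0<\delta\le1/10$ is fixed, and
\begin{equation}\label{eq:scales}
L:=\log R,\qquad r_0:=R^\delta,\qquad r_0^3\le r\le R,\qquad K:=\log(r/r_0^2).
\end{equation}
Note that $\delta L\le K\le L$.

\begin{proposition}[\textbf{Moving one or two clusters}]\label{pro:move}\mbox{}\\
Let $e$ be a unit vector. There is a random function $\Theta:\C\to[-1,1]$, depending on $r_0,r$ and $e$, with the following properties.

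\smallskip
\noindent\emph{(i)} For an absolute constant $c_0>0$, every $z$ and every configuration,
\begin{equation}\label{eq:JN}
\int_{D(z,r)}e^{c_0K|\Theta(y)|}\,dy\le Cr^2.
\end{equation}

\noindent\emph{(ii)} Let $n\in\{1,2\}$ and let $D(y_j,r)$, $1\le j\le n$, be disjoint disks in the bulk. There is an admissible field with $I\le CL$, supported in these disks and equal to $(-1)^{j-1}e$ on $D(y_j,r_0^2)$, whose stiffness is
\begin{equation}\label{eq:stiff}
Q=\frac\beta{2K}\sum_{j=1}^n\big(1+\Theta(y_j)\big)+O(K^{-2})+O_*(r_0^{-1/30}).
\end{equation}
\end{proposition}

\begin{proof}
We use a localized translation with a logarithmic profile, in the spirit of~\cite{FroPfi,Leb21}. Take the continuous function equal to $1$ up to $\log r_0^2+1$, to $0$ from $\log r-1$ on, and affine in between. Let $f$ be its mollification at scale $1/2$. Define
\[
v_e(z):=\dbar\big((e\bar z-\bar ez)f(\log|z|)\big),\qquad v:=\sum_j(-1)^{j-1}v_e(\cdot-y_j).
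\]
This field is divergence-free, and it is admissible for $E=\{y_1,\ldots,y_n\}$. A direct computation gives
\[
\dbar v_e=f'\,\frac{e\cdot z}{\bar z^2}+O\Big(\frac{|f''|}{|z|}\Big).
\]
Up to an error $O(K^{-2})$ in $L^1$, we thus have
\[
(\dbar v_e)^2=K^{-2}\,\Omega,\qquad\Omega(z):=\frac{(e\cdot z)^2}{\bar z^4}\,\mathbf 1_{r_0^2<|z|<r},\qquad\int|\Omega|=\pi K .
\]

The function $\sigma^2$ varies on scales at least $r_0^2$. By~\eqref{eq:crude}, we may convolve it with $\psi_0^2/\int\psi_0^2$ inside $T_2$, at a cost $O_*(Id^2r_0^{-1/2})$. This turns $T_2(\sigma^2)$ into $\pi^{-1}\int a_0\sigma^2$. Let $a:=a_0/\max(1,|a_0|)$ in the bulk and $a:=0$ elsewhere. Lemmas~\ref{lem:deriv}, \ref{lem:stress} and~\ref{lem:stab} give
\[
Q=\frac\beta{2\pi}\int\big(|\sigma|^2+\Re(a\sigma^2)\big)+O_*(Lr_0^{-1/20}).
\]
This is~\eqref{eq:stiff}, with
\[
\Theta(y):=\frac1{\pi K}\Re\int a(y+z)\,\Omega(z)\,dz .
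\]
Since $|a|\le1$, we have $|\Theta|\le1$.

In polar coordinates, $\Omega$ is a truncation of $|z|^{-2}e^{4i\theta}\cos^2(\theta-\arg e)$, which has mean zero on circles. By the Calder\'on--Zygmund theorem~\cite[Chapter~II]{Ste}, convolution with $\Omega$ has norm at most $Cq$ on $L^q(\C)$ for $q\ge2$, with $C$ absolute. On $D(z,r)$ the function $\Theta$ only involves $a\mathbf 1_{D(z,2r)}$. Hence $\int_{D(z,r)}|K\Theta|^q\le(Cq)^qr^2$, and summing the exponential series gives~\eqref{eq:JN}.
\end{proof}

\section{Proofs for Bragg peaks}\label{sec:Bragg}

\subsection{Translating by a complex vector}

We keep the notation~\eqref{eq:scales}, and define local Bragg amplitudes by
\[
\gamma(x):=e^{-|x|^2/(2L^2)}\vartheta(x/L^2),\qquad F_y:=\sum_j\gamma(x_j-y)e^{iG\cdot x_j}.
\]
Let $\cN_y:=X(D(y,3L^2))$. By~\eqref{eq:number}, $\cN_y=O_*(L^4)$.

\begin{proposition}[\textbf{Damping of a Fourier mode}]\label{pro:damp}\mbox{}\\
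Consider the setting of Proposition~\ref{pro:move} with $e=G/|G|$. Put $F=F_{y_1}$ if $n=1$ and $F=F_{y_1}\overline{F_{y_2}}$ if $n=2$, and let $\cN=\prod_j\cN_{y_j}$. Let $H$ depend only on the particles outside of the disks $D(y_j,r)$. For all $A,B>0$ and $0\le\tau\le BL$,
\[
|\E[FH]|\le C\,\E\Big[|H|\,\cN\exp\Big(-n|G|\tau+\frac{\beta\tau^2}{4K}\sum_j\big(1+\Theta(y_j)\big)\Big)\Big]+CR^{-A}\|H\|_2,
\]
where $C$ depends on $A,B,\delta$ but not on $G$.
\end{proposition}

\begin{proof}
\textbf{Step 1: resampling along the flow.} Let $\Phi^s$ be the flow of the field from Proposition~\ref{pro:move}. Let $T$ be independent of $X$, with density $w(t)\propto e^{-t^2/(2L^2)}\mathbf 1_{|t|\le L^2}$. Given $X$ and $T$, draw $s$ from the probability measure
\[
\pi_{X,T}(ds)\propto w(T+s)\,e^{S(s)}\,ds .
\]
This amounts to resampling $T$ from its conditional law given $\Phi^{-T}X$. Hence $(\Phi^sX,T+s)$ has the same law as $(X,T)$. The flow leaves $H$ unchanged, so
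\begin{equation}\label{eq:resample}
\E[FH]=\E\Big[H\int F(\Phi^sX)\,\pi_{X,T}(ds)\Big].
\end{equation}
For the same reason, $p:=\pi_{X,T}(|T+s|\ge L^2/2)$ satisfies
\begin{equation}\label{eq:tail}
\E\,p=\Prob(|T|\ge L^2/2)\le Ce^{-L^2/8}.
\end{equation}

\medskip
\noindent\textbf{Step 2: entire approximations.} We always have $|s|\le2L^2$. For such $s$ the flow translates the particles of $D(y_j,3L^2)$ rigidly by $(-1)^{j-1}se$, and no other particle reaches the support of $\gamma(\cdot-y_j)$. In particular $|F(\Phi^sX)|\le\cN$.

Let $\widetilde F(s)$ be obtained from $F(\Phi^sX)$ by keeping only those particles and removing the cut-off from $\gamma$. The error is at most $C\cN e^{-L^2/8}$. Now $\widetilde F(s)$ is $e^{in|G|s}$ times a sum of $\cN$ Gaussians in $s$. It is therefore entire, and
\begin{equation}\label{eq:Ftilde}
|\widetilde F(s+i\tau')|\le C\cN e^{-n|G|\tau'}\qquad\mbox{for }s\mbox{ real and }0\le\tau'\le BL .
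\end{equation}

Let $\Pi$ be the Taylor polynomial of $S$ at $0$, of degree $m$. Fix $A'$ large, then $m$ large in terms of $A'$ and $\delta$. Apply Markov's inequality to~\eqref{eq:deriv}, to the integral form of Taylor's remainder and to~\eqref{eq:stiff}. Outside of an event of probability $CR^{-A'}$, we get
\[
\sup_{|s|\le2L^2}|S(s)-\Pi(s)|\le R^{-A'},\qquad\max_{3\le k\le m}|S^{(k)}(0)|\le r_0^{-1/2},
\]
and~\eqref{eq:stiff} holds with an error at most $CK^{-2}$. By H\"older's inequality, the exceptional event contributes $O(R^{-A}\|H\|_2)$ to~\eqref{eq:resample}. So does the replacement of $F(\Phi^sX)e^{S(s)}$ by $\widetilde F(s)e^{\Pi(s)}$ on the good event.

The linear term of $\Pi$ has a real coefficient. Hence on the good event
\begin{equation}\label{eq:Pi}
\Re\Pi(s+i\tau')=S(s)+\tfrac12Q\tau'^2+O(1)\qquad\mbox{for }|s|\le2L^2,\ 0\le\tau'\le BL.
\end{equation}

\medskip
\noindent\textbf{Step 3: shifting the contour.} For $M\in[L^2/2,L^2]$, restrict the integral to $|T+s|\le M$. The discarded part is at most $C\cN p$. The integrand is now the entire function $\widetilde F(s)e^{\Pi(s)-(T+s)^2/(2L^2)}$, divided by the normalization of $\pi_{X,T}$. We move the segment of integration up by $i\tau$. The Gaussian factor grows by at most $e^{B^2/2}$.

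By~\eqref{eq:Ftilde} and~\eqref{eq:Pi}, the upper segment contributes at most
\[
C\cN\exp\big(-n|G|\tau+\tfrac12Q\tau^2\big).
\]
Since $Q\le C/L$, the two vertical sides contribute at most $\cN R^C$ times the density of $\pi_{X,T}$ at $-T\pm M$. After averaging over $M$, this is at most $\cN R^Cp$. By~\eqref{eq:tail} and $p\le1$, the terms containing $p$ contribute $O(R^{-A}\|H\|_2)$. It remains to insert~\eqref{eq:stiff}, noting that $K^{-2}\tau^2=O(1)$.
\end{proof}

\subsection{Averaging over positions}

\begin{proof}[Proof of Theorem~\ref{thm:Bragg}]
Let $\eta_0:=2c_0$ and $\phi_R:=\phi((\cdot-x_0)/R)$. On $\phi_R$ and its derivatives, convolution with $\gamma/\int\gamma$ acts as the identity plus a series in $L^2\Delta$, up to any negative power of $R$. Inverting finitely many terms of this series, we find a bounded function $\psi$, supported in $D(x_0,R)$, with $\psi*\gamma=\phi_R+O(R^{-2})$. Hence $\cA_R(G)=\int\psi(y)F_y\,dy+O_*(1)$, and
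\begin{equation}\label{eq:double}
\E|\cA_R(G)|^2\le C+C\iint_{D(x_0,R)^2}\big|\E[F_y\overline{F_{y'}}]\big|\,dy\,dy'.
\end{equation}
The pairs with $|y-y'|<2r_0^3$ contribute at most $CL^8R^{2+6\delta}$. We group the others according to $2r\le|y-y'|<4r$, with $r/r_0^3$ a power of $2$. To each group we apply Proposition~\ref{pro:damp} with $n=2$ and $H=1$.

Take first $\tau=K|G|/\beta$. Since $\Theta\le1$, the exponential is at most $e^{-\eta K/2}$. The group then contributes at most $CL^8R^2r^2e^{-\eta K/2}+C$.

If $\eta\le\eta_0$, take instead $\tau=2K|G|/\beta$. The exponential becomes
\[
e^{-\eta K}\,e^{\eta K\Theta(y)/2}\,e^{\eta K\Theta(y')/2}.
\]
It is always at most $1$. By~\eqref{eq:number}, outside of an event of probability $O(R^{-10})$, we have $\cN_y\le R^\delta$ for all $y\in D(x_0,R)$. Since $\eta/2\le c_0$, we can integrate in $y'$ and then in $y$ using~\eqref{eq:JN}, for each configuration. The group contributes at most $CR^{2+2\delta}r^2e^{-\eta K}+C$.

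In both cases we recall that $e^K=rR^{-2\delta}$, and we sum over the $O(L)$ values of $r\le R$. This bounds~\eqref{eq:double} by $CR^{2+(7+2\eta)\delta}(1+R^{2-\eta_*})$. Choosing $\delta$ small completes the proof.
\end{proof}

\section{Proofs for correlation functions}\label{sec:corr}

\subsection{Pinning charges}

The next lemma lets us pass from test functions to pointwise values. The use of subharmonicity is as in~\cite{AmeTro,Tho}. Let $\beta':=\min(\beta,1)$.

\begin{lemma}[\textbf{Regularity in the pinned charges}]\label{lem:pinned}\mbox{}\\
Let $w_1,\ldots,w_k$ be in the bulk, and let $Y\ge0$ depend only on the particles outside of $\bigcup_aD(w_a,2)$. Define $\rho_k^Y$ by inserting $Y$ in the integral~\eqref{eq:rho}. On $\prod_aD(w_a,1/2)$, the function $\rho^Y_k$ is bounded and $\beta'$-H\"older continuous, with norm at most $C_k\|Y\|_2$.
\end{lemma}

\begin{proof}
As a function of the position $z$ of one charge, $P_N$ has the form $|q(z)|^\beta e^{-\beta|z-w_a|^2/2}$ with $q$ entire. Since $|q|^\beta$ is subharmonic, its supremum on $D(w_a,1)$ is at most $C\int_{D(w_a,2)}P_N\,dz$. By Cauchy's estimate, the same integral bounds the $\beta'$-H\"older norm of $P_N$ on $D(w_a,1/2)$. We apply this to each pinned charge in turn, and integrate over the mobile ones. The norm of $\rho_k^Y$ is then at most $C\,\E[Y\prod_aX(D(w_a,2))]$, and we conclude with~\eqref{eq:number}.
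\end{proof}

\subsection{Removing high frequencies}

Let $D(w,R)$ lie in the bulk. In this subsection $H$ denotes any variable depending only on the particles outside of $D(w,R/2)$. For $L^2\le\ell\le\sqrt R$, put
\[
\chi_\ell:=\frac1{\int\gamma}\int_{D(w,2\ell)}\gamma(\cdot-y)\,dy .
\]
This function equals $1$ on $D(w,\ell)$ and vanishes outside of $D(w,3\ell)$. We write $f(x)=\int\widehat f(G)e^{iG\cdot x}dG$. Let $\varphi_t$ be the radial Schwartz function whose convolution is the Fourier multiplier $\vartheta(G/2t)$.

\begin{corollary}[\textbf{Influence of distant charges}]\label{cor:filter}\mbox{}\\
Let $B>0$ be fixed.

\smallskip
\noindent\emph{(i)} For $0<t\le B$ and $\widehat f\in L^1$,
\[
\big|\E\big[X\big(\chi_\ell(f-f*\varphi_t)\big)H\big]\big|\le C\ell^2L^2R^{-t^2/(4\beta)}\|\widehat f\|_{L^1}\|H\|_2 .
\]

\noindent\emph{(ii)} Let $f$ be supported in $D(w,L)$, with $\|f\|_{L^1}\le1$ and $\|\widehat f\|_{L^1}\le L^B$. Then $\nu(f)=Y+Y'$, where $Y$ depends only on the particles in $D(w,3L^2)$, and
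\[
\|Y\|_2\le C\frac{\log L}L,\qquad|\E[Y'H]|\le CL^{-B}\|H\|_2 .
\]
\end{corollary}

\begin{proof}
For (i), the statistic is a superposition of the amplitudes $F_y$ with $|y-w|\le2\ell$ and $|G|\ge t$. Its total weight is at most $C\ell^2L^{-2}\|\widehat f\|_{L^1}$. Apply Proposition~\ref{pro:damp} with $n=1$, $\delta=1/10$, $r=R/4$ and $\tau=Kt/\beta$. The exponential is at most $e^{-Kt^2/(2\beta)}\le R^{-t^2/(4\beta)}$, and $\|\cN\|_2\le CL^4$.

For (ii), take $\ell=L^2$ and $t^2=B'(\log L)/L$. Put
\[
Y:=X\big(\chi_\ell(f*\varphi_t)\big)-\mu(f),\qquad Y':=X\big(\chi_\ell(f-f*\varphi_t)\big).
\]
For $B'$ large, the bound on $Y'$ follows from (i). For $y\in D(w,L)$, the function $\chi_\ell\varphi_t(\cdot-y)$ has amplitude $O(t^2)$, and it is smooth and rapidly decaying at scale $1/t$. By~\eqref{eq:fluct} and a partition of unity, its fluctuation is $O_*(t^2)$. Its integral is $1+O(L^{-1})$. Integrating against $f(y)\,dy$ gives the bound on $Y$.
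\end{proof}

\subsection{Clustering}

Let $j_\epsilon$ be a smooth radial mollifier supported in $D(0,\epsilon)$.

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Take $\epsilon=L^{-1/\beta'}$, $f=j_\epsilon(\cdot-w_1)$ and
\[
H=\sum_{i_2,\ldots,i_k\ \mathrm{distinct}}\ \prod_{a=2}^kj_\epsilon(x_{i_a}-w_a),
\]
with $H=1$ if $k=1$. By Lemma~\ref{lem:pinned},
\[
\rho_k(w_1,\ldots,w_k)-\frac1\pi\rho_{k-1}(w_2,\ldots,w_k)=\E[\nu(f)H]+O(1/L).
\]
Both $\|\widehat f\|_{L^1}$ and $\|H\|_2$ are bounded by powers of $L$. We use Corollary~\ref{cor:filter}(ii) with $w=w_1$ and $B$ large, which gives $\E[Y'H]=O(1/L)$. Finally $\E[|Y|H]$ is an average of $\rho_{k-1}^{|Y|}$. By Lemma~\ref{lem:pinned}, it is at most $C\|Y\|_2\le C(\log L)/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
\textbf{Step 1: symmetries.} Rotation invariance is inherited from~\eqref{eq:Gibbs}. Use Proposition~\ref{pro:move} with $n=1$, $y_1=0$ and $r=R$. For fixed $s$, \eqref{eq:deriv} and~\eqref{eq:stiff} give $\E|S(s)+S(-s)|\le C/L$. Hence
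\[
\E e^{S(s)/2}+\E e^{S(-s)/2}\ge2\,\E e^{(S(s)+S(-s))/4}\ge2-C/L .
\]
Each term on the left is a Hellinger affinity, and so is at most $1$. The laws of $X$ and $\Phi^sX$ are therefore at total variation distance $O(L^{-1/2})$. On $D(0,r_0)$, the map $\Phi^s$ is the translation by $se$. Letting $N\to\infty$ and then $R\to\infty$ gives translation invariance.

By Lemma~\ref{lem:pinned} and~\eqref{eq:number}, $\rho_1$ and $\rho_2$ converge locally uniformly along the subsequence to the correlation functions of the limit. The intensity is $1/\pi$ by Theorem~\ref{thm:cluster}. We write the limiting two-point function as $\pi^{-2}+h(x-y)$, with $h$ bounded, continuous and radial.

\medskip
\noindent\textbf{Step 2: high frequencies.} Let $|x|=R$ and $\epsilon=R^{-1/\beta'}$. Apply Corollary~\ref{cor:filter}(i) with $w=0$, $\ell=\sqrt R$, $f=j_\epsilon$ and $H=X(j_\epsilon(\cdot-x))$. Both $\|\widehat f\|_{L^1}$ and $\|H\|_2$ are $O(\epsilon^{-2})$. We can thus fix $t$, depending only on $\beta$, so that the bound is $O(1/R)$. With Lemma~\ref{lem:pinned} this gives
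\[
\rho_2(0,x)=\int\chi_\ell(y)\varphi_t(y)\rho_2(y,x)\,dy+O(1/R).
\]
Since $\varphi_t$ decays rapidly and has integral $1$, the limit $N\to\infty$ yields
\begin{equation}\label{eq:lowpass}
h(x)=h*\varphi_t(x)+O(1/R).
\end{equation}

\medskip
\noindent\textbf{Step 3: low frequencies.} We now work with the limiting process. Write $\varphi_t=f_1*f_2$. Here $f_2$ is a fixed mollifier, narrow enough that $\widehat f_2$ does not vanish for $|G|\le2t$, and $f_1$ is a radial Schwartz function. Put $H_x:=\nu(f_2(\cdot-x))$. Then
\begin{equation}\label{eq:cov}
h*\varphi_t(x)+\pi^{-1}\varphi_t(x)=\E[\nu(f_1)H_x]=\E[UH_x],
\end{equation}
where $U$ is the conditional expectation of $\nu(f_1)$ given the particles outside of $\overline{D(0,R/2)}$.

Corollary~\ref{cor:filter}(ii) applies to a constant multiple of $f_1\vartheta(\cdot/L)$. The resulting bound on $\E[\nu(f)H]$ passes to the limit for bounded, continuous and local $H$, and then to all $H$ in $L^2$ by density. The rest of $f_1$ contributes $O(1/L)$ in $L^2$. Therefore
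\begin{equation}\label{eq:U}
\|U\|_2\le C(\log L)/L .
\end{equation}

Translations act on $L^2$ as a continuous unitary group. Let $\mathfrak m_U$ and $\mathfrak m$ be the spectral measures of $U$ and $H_0$, and let $\mathfrak m'$ be their cross-spectral measure. Both variables are invariant under rotations. The function $y\mapsto\E[UH_y]$ is thus radial, and
\[
\E[UH_x]=\int J_0(|G|R)\,d\mathfrak m'(G),
\]
with $J_0$ the Bessel function. From $|J_0(u)|\le Cu^{-1/2}$ and the Cauchy--Schwarz inequality,
\[
|\E[UH_x]|\le\frac C{\sqrt R}\,\mathfrak m_U(\C)^{1/2}\Big(\int\frac{d\mathfrak m(G)}{|G|}\Big)^{1/2}.
\]
The measure $\mathfrak m$ is finite. Applying~\eqref{eq:fluct} to $f_2*j_\ell$ shows that $\mathfrak m(D(0,1/\ell))\le C\ell^{-4}$ for $\ell\ge1$. So the last integral is bounded. Since $\mathfrak m_U(\C)=\|U\|_2^2$, combining this estimate with~\eqref{eq:lowpass}, \eqref{eq:cov} and~\eqref{eq:U} proves~\eqref{eq:pair}.
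\end{proof}

\appendix

\section{Some fluctuation bounds}\label{app}

\subsection{Linear statistics}

We use two published results, which we state in the units of~\eqref{eq:Gibbs}.

\medskip
\noindent(a) \cite[Corollary~2.1]{Ser}. There are $c,C>0$ such that the following holds. If $f$ is supported in a square of side $\ell\ge C$ lying in the bulk, and $\|D^mf\|_\infty\le\ell^{-m}$ for $m\le3$, then $\E e^{c|\nu(f)|}\le C$.

\smallskip
\noindent(b) \cite[Theorem~1 and its proof]{LebSer}. For every $f\in C_c^\infty(\C)$, possibly overlapping the boundary of the unit disk, the Laplace transform of $\nu(f(\cdot/\sqrt N))$ converges to that of a Gaussian variable. In particular its moments are bounded in $N$.

\medskip
In~\cite{Ser} the centering is by the thermal equilibrium measure. For our quadratic potential its density in the bulk differs from $1/\pi$ by less than any power of $1/N$, see~\cite[Section~2.1]{Ser}, so this makes no difference.

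It follows that for every $q<\infty$ there are $C$ and $m_0$ such that
\begin{equation}\label{eq:fluct}
\|\nu(f)\|_q\le C\max_{m\le m_0}\ell^m\|D^mf\|_\infty
\end{equation}
in two cases: if $f$ is supported in a disk of radius $\ell\ge1$ lying in the bulk, or if $\ell\ge c\sqrt N$ and $f$ is arbitrary.

The first case follows from (a) and a partition of unity. For the second, let $\chi:=\vartheta(\cdot/(4\sqrt N))$. The bound for $\chi f$ follows from (b) and the uniform boundedness principle, applied on the Fr\'echet space of smooth functions supported in $\overline{D(0,4)}$. For the rest we have $|\nu((1-\chi)f)|\le\|f\|_\infty X(1-\chi)=\|f\|_\infty|\nu(\chi)|$.

In particular, for $x$ in the bulk,
\begin{equation}\label{eq:number}
X(D(x,1))=O_*(1).
\end{equation}

\subsection{Quadratic statistics}

Let $\lambda=r_0+\operatorname{dist}(\,\cdot\,,E)$, with $E$ in the bulk and $r_0\geq 1$. Put $\ell(x,y):=1+\min(|x-y|,\lambda(x))$. The pair of lengths $\ell(x,y),\ell(y,x)$ is slowly varying on $\C^2$. By~\cite[Theorem~1.4.10]{Hor}, there is a smooth partition of unity of bounded overlap, subordinate to products $D\times D'$ of disks whose radii $\ell,\ell'$ are small fixed multiples of these lengths. We call these products \emph{bricks}. They are of two kinds.

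\medskip
\noindent$\bullet$ \emph{Near} bricks have $|x-y|\lesssim\lambda(x)$, and both radii comparable to $1+|x-y|$. For each dyadic radius $\ell$ there are $O(\ell^{-2})$ of them per unit area.

\smallskip
\noindent$\bullet$ \emph{Far} bricks have $|x-y|\gtrsim\lambda(x)+\lambda(y)$, and radii comparable to $\lambda(x)$ and $\lambda(y)$. There is a bounded number of them for each pair of disks $D(x,\lambda(x)/4)$, $D(y,\lambda(y)/4)$.

\medskip
The \emph{size} $|k|_{D\times D'}$ of a kernel is the supremum on the brick of $\ell^m\ell'^{m'}|D_x^mD_y^{m'}k|$, over $m,m'$ up to a fixed order depending on $q$. On the bricks that come within distance $1$ of the diagonal, it is just $\sup|k|$.

\begin{lemma}[\textbf{Summing over bricks}]\label{lem:bricks}\mbox{}\\
If $k$ vanishes unless $x$ or $y$ is in the bulk, then
\[
\|\langle k\rangle\|_q\le C_q\sum_{D\times D'}|k|_{D\times D'}.
\]
\end{lemma}

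\begin{proof}
By the triangle inequality it suffices to treat a kernel supported in one brick. Each of the two disks either lies in a slightly larger bulk or has radius at least $c\sqrt N$. So~\eqref{eq:fluct} applies to both. For a brick close to the diagonal we use~\eqref{eq:number}.

Otherwise, expand $k$ in a double Fourier series on squares containing $D$ and $D'$, and multiply by cut-offs. This gives $k=\sum_ic_if_i(x)g_i(y)$, where $f_i,g_i$ are normalized as in~\eqref{eq:fluct} and $\sum_i|c_i|\le C|k|_{D\times D'}$. Hence
\begin{equation}\label{eq:onebrick}
\Big\|\iint k\,d\nu\,d\nu\Big\|_q\le\sum_i|c_i|\,\|\nu(f_i)\|_{2q}\|\nu(g_i)\|_{2q}\le C_q|k|_{D\times D'}.\qedhere
\end{equation}
\end{proof}

The estimate~\eqref{eq:onebrick} holds for any smooth kernel on a product of such disks, whether or not it meets the diagonal, provided that derivatives are included in its size. It also holds for the measures $\nu_1,\nu_2$ of Lemma~\ref{lem:stress}, with the additional factors from~\eqref{eq:marked}.

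\begin{thebibliography}{99}

\bibitem{AlaJan} A.~Alastuey and B.~Jancovici, On the classical two-dimensional one-component Coulomb plasma, \emph{J. Physique} 42 (1981).

\bibitem{AmeTro} Y.~Ameur and E.~Troedsson, Remarks on the one-point density of Hele-Shaw $\beta$-ensembles, preprint (2024).

\bibitem{ArmSer} S.~Armstrong and S.~Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021).

\bibitem{BBNY} R.~Bauerschmidt, P.~Bourgade, M.~Nikula and H.-T.~Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019).

\bibitem{Bor} M.~Born, On the stability of crystal lattices I, \emph{Proc. Cambridge Philos. Soc.} 36 (1940).

\bibitem{BouLeb} J.~Boursier and T.~Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{Fis} D.~S.~Fisher, Flux-lattice melting in thin-film superconductors, \emph{Phys. Rev. B} 22 (1980).

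\bibitem{FroPfi} J.~Fr\"ohlich and C.~Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Jan} B.~Jancovici, Infinite susceptibility without long-range order: the two-dimensional harmonic ``solid'', \emph{Phys. Rev. Lett.} 19 (1967).

\bibitem{Leb21} T.~Lebl\'e, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.

\bibitem{Leb24} T.~Lebl\'e, DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP, arXiv:2410.04958.

\bibitem{LebSer} T.~Lebl\'e and S.~Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{Lew} M.~Lewin, Coulomb and Riesz gases: the known and the unknown, \emph{J. Math. Phys.} 63 (2022).

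\bibitem{MarMer} F.~Martinelli and D.~Merlini, A refined Mermin argument for the two-dimensional jellium, \emph{J. Stat. Phys.} 34 (1984).

\bibitem{McBSpe} O.~McBryan and T.~Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977).

\bibitem{Mer} N.~D.~Mermin, Crystalline order in two dimensions, \emph{Phys. Rev.} 176 (1968).

\bibitem{NelHal} D.~R.~Nelson and B.~I.~Halperin, Dislocation-mediated melting in two dimensions, \emph{Phys. Rev. B} 19 (1979).

\bibitem{Ric} T.~Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, \emph{Comm. Math. Phys.} 274 (2007).

\bibitem{Rou} N.~Rougerie, Free-energy variations for determinantal 2D plasmas with holes, arXiv preprint (October 2025).

\bibitem{Ser} S.~Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023), arXiv:2003.11704.

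\bibitem{Ste} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Tho} E.~Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).

\end{thebibliography}

\end{document}
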